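\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Ex}[Thm]{Example}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Cen}{\mathrm{Cen}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\pr}{\mathrm{pr}}
\begin{document}

\title{\bf The topology of the absolute Galois group of a number field is unique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Krull topology on the absolute Galois group of a number
field can be recovered from the abstract group. Hence the Neukirch--Uchida
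theorem holds without its continuity hypothesis, and every abstract
automorphism of $\Gal(\overline\QQ/\QQ)$ is inner. More generally, let $G$
be a compact group with no nontrivial closed normal prosolvable subgroup.
Then every abstract isomorphism between $G$ and a Polish group, or a
$\sigma$-compact locally compact group, is a homeomorphism.
No finite generation is assumed.
\end{abstract}

By work of J.~Neukirch \cite{Neu}, K.~Uchida \cite{U1}, M.~Ikeda \cite{Ike}
and K.~Iwasawa, every topological isomorphism between the absolute Galois
groups of two number fields comes from an isomorphism of fields. F.~Pop
\cite{Pop} extended this to finitely generated fields. For several other
kinds of compact groups, isomorphisms are known to be topological
automatically. This goes back to \'E.~Cartan \cite{Car} and
B.~van der Waerden \cite{vdW} for compact semisimple Lie groups. For
finitely generated profinite groups it is a consequence of the theorem of
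N.~Nikolov and D.~Segal \cite{NS}. Uniqueness of the topology within larger
classes of groups was proved for compact simple Lie groups by R.~Kallman
\cite{Ka} and for all absolutely simple Lie groups by L.~Kramer \cite{Kr}.
The results closest to ours are those of P.~Gartside and B.~Peji\'c \cite{GP}
and of O.~Braun, K.~H.~Hofmann and L.~Kramer \cite{BHK}. Between them, these
papers treat finitely generated profinite groups and compact connected
semisimple groups.

None of these uniqueness theorems applies to $\Gal(\overline\QQ/\QQ)$. This
group maps onto $(\ZZ/2)^\NN$. It is therefore not finitely generated, and it
has subgroups of finite index which are not open. The problem is whether the
abstract group can nevertheless tell the open subgroups from the others.
As far as we know, it has been open even whether $\Gal(\overline\QQ/\QQ)$
has a discontinuous automorphism. For number fields, our answer reads as
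follows.

\medskip\noindent\textbf{Theorem}
{\em Let $K$ be a number field. The Krull topology is the only group
topology on $\Gal(\overline K/K)$ which is Polish, or locally compact and
$\sigma$-compact. Two number fields whose absolute Galois groups are
isomorphic as abstract groups are isomorphic, and every abstract
automorphism of $\Gal(\overline\QQ/\QQ)$ is inner.}

\medskip\noindent
This is contained in Theorem~\ref{Hilbertian} and Corollary~\ref{NU}. The
underlying results on profinite and on compact groups are
Theorems~\ref{Profinite} and~\ref{Compact}.

The strategy is taken from Kramer \cite{Kr}, who builds on Kallman and van der
Waerden. One constructs small neighborhoods of the identity by purely group
theoretic operations. Such sets remain $\sigma$-compact or analytic
when the topology is changed, and this forces continuity.
In \cite{Kr} the operations are centralizers, conjugacy classes and
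commutators, and the inverse function theorem shows that they produce
neighborhoods. We allow arbitrary systems of equations, and we replace the
inverse function theorem by Theorem~\ref{Isolated}, which is the main new
step. Its proof depends, through Theorems~\ref{NikSeg} and~\ref{Lifting},
on the classification of the finite simple groups.

\begin{Not}\label{Notation}
Topological groups are Hausdorff. A homomorphism is called \emph{abstract}
if it is not assumed to be continuous. We write $[a,b]=aba^{-1}b^{-1}$, and
the automorphism \emph{induced} by $g$ is $x\mapsto gxg^{-1}$.

A compact group is \emph{prosolvable} if it is an inverse limit of solvable
Lie groups; finite groups count as Lie groups. We call a compact group
\emph{radical-free} if it has no nontrivial closed normal prosolvable
subgroup. Thus a finite group is radical-free if and only if it has no
nontrivial abelian normal subgroup. Its socle is then a direct product of
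nonabelian simple groups.

For a profinite group $G$, let $\Rad(G)$ be the intersection of all open
normal subgroups $N$ for which $G/N$ is radical-free. This is the largest
closed normal prosolvable subgroup of $G$. Indeed, it contains every such
subgroup, and its image in any continuous finite quotient $E$ lies in the
solvable radical of $E$. So $G$ is radical-free if and only if $\Rad(G)=1$.

A topological group is \emph{admissible} if it is Polish, or locally compact
and $\sigma$-compact. A compact group $G$ is \emph{rigid} if every abstract
isomorphism from an admissible group to $G$ is a homeomorphism.
\end{Not}

\begin{Def}\label{Equational}
A subset $X$ of a group $G$ is \emph{equational} if there are finitely many
words $w_1,\ldots,w_r$ in variables $x,y_1,\ldots,y_k$ and in constants from
$G$ such that
\[
X=\{x\in G\mid \text{there is }y\in G^k\text{ with }
w_1(x,y)=\cdots=w_r(x,y)=1\}.
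\]
(In model theory these are the primitive positive definable sets.)
Conjugacy classes are equational. So are translates, finite products and
finite intersections of equational sets, as well as their images and
preimages under the maps $x\mapsto[a,x]$. Abstract isomorphisms preserve
equational sets.

If $G$ is a topological group, then an equational set is a projection of a
closed subset of $G^{k+1}$. It is therefore compact if $G$ is compact,
$\sigma$-compact if $G$ is $\sigma$-compact, and analytic if $G$ is Polish.
\end{Def}

We need two standard facts about admissible groups.

\begin{Thm}[Open Mapping Theorem]\label{Open}
A continuous bijective homomorphism from an admissible group $\Gamma$ to a
compact group $G$ is a homeomorphism.
\end{Thm}
\begin{proof}
For locally compact $\sigma$-compact $\Gamma$, see Hewitt--Ross
\cite[5.29]{HR}. If $\Gamma$ is Polish, then the compact space $G$ has a
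countable network and is thus metrizable, see Engelking \cite[3.1.19]{En}.
Now apply the open mapping theorem for Polish groups, see Rosendal--Suarez
\cite[\S2]{RS}.
\end{proof}

\begin{Thm}\label{Pettis}
Let $W$ be an equational subset of an admissible group $\Gamma$. If finitely
many translates of $W$ cover $\Gamma$, then $WW^{-1}$ is an identity
neighborhood.
\end{Thm}
\begin{proof}
By Baire's theorem, $W$ is not meager. If $\Gamma$ is $\sigma$-compact, then
$W$ is a countable union of compact sets, and one of them has an interior
point. If $\Gamma$ is Polish, then $W$ is analytic and hence has the Baire
property. The claim is then Pettis' theorem; see Kechris
\cite[21.6 and 9.9]{Ke}.
\end{proof}

Our continuity criterion is modeled on \cite[Thm.~7]{Kr}.

\begin{Thm}\label{Criterion}
Let $G$ be a compact group, let $\Gamma$ be an admissible group and let
$\phi:\Gamma\to G$ be an abstract isomorphism. If $V\subseteq G$ is an
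equational identity neighborhood, then $\phi^{-1}(VV^{-1})$ is an identity
neighborhood in $\Gamma$. If the equational identity neighborhoods of $G$
have trivial intersection, then they form a neighborhood basis at the
identity, and $G$ is rigid.
\end{Thm}
\begin{proof}
Finitely many translates of $V$ cover $G$. So Theorem~\ref{Pettis} applies to
the equational set $\phi^{-1}(V)$, and this gives the first claim.
The equational identity neighborhoods are compact, and their family is closed
under finite intersections. If they intersect in $\{1\}$, then by compactness
every open set containing $1$ contains one of them. In that case the sets
$VV^{-1}$ also form a neighborhood basis. Hence $\phi$ is continuous, and it
is a homeomorphism by Theorem~\ref{Open}.
\end{proof}

It remains to find equational neighborhoods. In a profinite group we obtain
them from the following two results.

\begin{Thm}[Nikolov--Segal]\label{NikSeg}
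In a topologically finitely generated profinite group, every subgroup of
finite index is open.
\end{Thm}
\begin{proof}
See \cite[Thm.~1.1]{NS}.
\end{proof}

\begin{Thm}[Gasch\"utz, Lucchini--Menegazzo]\label{Lifting}
Let $X$ be a finite group with a unique minimal normal subgroup $M$, and
assume that $M$ is nonabelian. Suppose that $d\geq2$ and that
$x_1,\ldots,x_d$ generate $X$ modulo $M$. Then there are
$m_1,\ldots,m_d\in M$ such that $x_1m_1,\ldots,x_dm_d$ generate $X$.
\end{Thm}
\begin{proof}
Lucchini and Menegazzo \cite{LM} show that the minimal number of generators
of $X$ is the maximum of $2$ and the minimal number of generators of $X/M$.
So $X$ can be generated by $d$ elements. By Gasch\"utz' lemma \cite{Ga}, every
generating $d$-tuple of $X/M$ then lifts to a generating $d$-tuple of $X$.
\end{proof}

\begin{Lem}\label{Adjust}
Let $E$ be a finite group and let $M=T_1\times\cdots\times T_n$ be a normal
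subgroup, where the $T_i$ are nonabelian simple groups. Let $d\geq2$ and
$a_1,\ldots,a_d,b\in E$. After changing these elements within their cosets
modulo $M$, we may assume that the following hold for every $i$.
\begin{enumerate}
\item[\rm(i)] Every inner automorphism of $T_i$ is induced by an element of
$A=\langle a_1,\ldots,a_d\rangle$ which normalizes $T_i$.
\item[\rm(ii)] Let $\ell\geq1$ be minimal such that $b^\ell$ normalizes
$T_i$. Then the automorphism of $T_i$ induced by $b^\ell$ is not an inner
automorphism of order at most $2$.
\end{enumerate}
\end{Lem}
\begin{proof}
The group $E$ permutes the factors $T_i$, and the permutation induced by an
element depends only on its coset modulo $M$.

Let $P$ be the product of the factors in one $A$-orbit, and let $X$ be the
group of automorphisms of $P$ induced by $AM$. Then $\Inn(P)$ is a minimal
normal subgroup of $X$. Its centralizer in $X$ is trivial, because $P$ is
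centerless, so it is the only minimal normal subgroup.
By Theorem~\ref{Lifting} we can multiply $a_1,\ldots,a_d$ by elements of $P$
in such a way that they induce generators of $X$. This has no effect on
their action on the factors outside $P$. We do this for each orbit and
obtain~(i).

Next, choose a factor $T_i$ in a cycle of $b$ of length $\ell$, and let
$\beta$ be the automorphism of $T_i$ induced by $b^\ell$. An element
$t\in T_i$ centralizes all other factors. Hence $(bt)^\ell$ acts on $T_i$ by
$x\mapsto\beta(txt^{-1})$. If $\beta$ is not inner, we put $t=1$. If $\beta$
is inner, then we can reach every inner automorphism in this way. We choose
one of order greater than $2$, which exists because $T_i$ is nonabelian and
centerless. Replacing $b$ by $bt$ gives~(ii) for $T_i$. Conjugation by the
powers of the new element $b$ then gives~(ii) for all factors in the cycle.
The other cycles are not affected, so we may treat them one at a time.
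\end{proof}

\begin{Def}\label{Marking}
Let $Q$ be a finite radical-free group, with socle
$S_1\times\cdots\times S_r$, where the $S_j$ are simple. We fix generators
$q_1,\ldots,q_d$ of $Q$, with $d\geq2$. We also fix an involution $s_j$ in
each $S_j$, using the Feit--Thompson theorem, and put $s=s_1\cdots s_r$.

Let $E$ be a finite group and let $\rho:E\to Q$ be a surjective homomorphism.
A \emph{marking} of $(E,\rho)$ is a tuple $(a_1,\ldots,a_d,b)$ in $E$ with
the following property. For every subgroup $H\subseteq E$ containing the
tuple, there is exactly one homomorphism $H\to Q$ with
\[
a_1\mapsto q_1,\quad\ldots,\quad a_d\mapsto q_d,\quad b\mapsto s,
\]
and it is the restriction of $\rho$.

Suppose that $\rho$ factors through a quotient $\bar E$ of $E$. Then the
image of a marking of $E$ is a marking of $\bar E$, as one sees by pulling
back subgroups and homomorphisms from $\bar E$ to $E$.
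\end{Def}

The point of the next lemma is that $d$ depends only on $Q$, whereas $E$
may need arbitrarily many generators.

\begin{Lem}\label{Finite}
Every pair $(E,\rho)$ as in No.~\ref{Marking} has a marking.
\end{Lem}
\begin{proof}
We use induction on $|\ker\rho|$. If $\rho$ is bijective, then the preimages
of $q_1,\ldots,q_d,s$ generate $E$ and form a marking. Otherwise, let $M$ be a
minimal normal subgroup of $E$ contained in $\ker\rho$. We lift a marking of
$E/M$ to a tuple $(a_1,\ldots,a_d,b)$ in $E$. If $M$ is abelian, any lift will
do. If $M$ is nonabelian, then $M=T_1\times\cdots\times T_n$ is a product of
nonabelian simple groups, and we choose a lift which satisfies (i) and (ii)
of Lemma~\ref{Adjust}.

Let $H$ be a subgroup containing this tuple, and let $\psi:H\to Q$ be a
homomorphism with $\psi(a_i)=q_i$ for all $i$ and with $\psi(b)=s$. Put
$D=H\cap M$. It suffices to show that $\psi(D)=1$. For then $\psi$ factors
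through $HM/M$, which contains the marking of $E/M$, and thus
$\psi=\rho|_H$. Since $\psi$ is onto, $\psi(D)$ is normal in $Q$.
There are two cases.

\medskip\noindent
Case (A): \emph{$M$ is abelian.} Then $\psi(D)$ is an abelian normal subgroup
of $Q$, and hence trivial.

\medskip\noindent
Case (B): \emph{$M$ is nonabelian.} The projection $\pr_i:M\to T_i$ commutes
with conjugation by every element that normalizes $T_i$. As $D$ is normal
in $H$, condition (i) shows that $\pr_i(D)$ is normal in $T_i$. So $\pr_i(D)$
is either trivial or equal to $T_i$. Thus $D$ is a subdirect product of
nonabelian simple groups, and it is therefore a direct product
$D=D_1\times\cdots\times D_m$ of nonabelian simple groups.

Assume that $\psi(D)\neq1$. Then $\psi(D)$ is a normal subgroup of $Q$ which
is a direct product of nonabelian simple groups. Such a subgroup is a product
of some of the factors $S_j$ of the socle. Hence $\psi$ maps some $D_k$
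isomorphically onto some $S_j$. No other factor of $D$ is mapped onto $S_j$,
because distinct factors commute. Now $b$ permutes the factors of $D$, and
$\psi(b)=s$ normalizes $S_j$. It follows that $b$ normalizes $D_k$.
Under the isomorphism $D_k\cong S_j$, the action of $b$ becomes conjugation
by $s_j$. So $b$ induces an inner automorphism of order $2$ on $D_k$.

Choose $i$ with $\pr_i(D_k)\neq1$. This group is normal in $\pr_i(D)=T_i$, so
$\pr_i:D_k\to T_i$ is an isomorphism. Let $\ell$ be as in (ii). The
isomorphism commutes with conjugation by $b^\ell$. Hence $b^\ell$ induces an
inner automorphism of order at most $2$ on $T_i$. This contradicts~(ii).
\end{proof}

We can now show that a continuous radical-free finite quotient is determined,
among all abstract homomorphisms, by finitely many of its values.

\begin{Thm}\label{Isolated}
Let $G$ be a profinite group and let $\rho:G\to Q$ be a continuous
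homomorphism onto a finite radical-free group. Then there is a finite subset
$B\subseteq G$ such that $\rho$ is the only abstract homomorphism $G\to Q$
which agrees with $\rho$ on $B$.
\end{Thm}
\begin{proof}
We keep the notation of No.~\ref{Marking}. For an open normal subgroup $N$ of
$G$ with $N\subseteq\ker\rho$, let $Z_N\subseteq G^{d+1}$ be the set of tuples
whose image in $G/N$ is a marking. This set is closed, and it is nonempty by
Lemma~\ref{Finite}. If $N'\subseteq N$, then $Z_{N'}\subseteq Z_N$ by the last
remark in No.~\ref{Marking}. By compactness there is a tuple which lies in all
$Z_N$. Let $B$ be the set of its entries.

Suppose that $\psi:G\to Q$ is an abstract homomorphism which agrees with $\rho$
on $B$, and let $x\in G$. Let $L$ be the closed subgroup generated by $B$ and
$x$. By Theorem~\ref{NikSeg}, the kernel of $\psi|_L$ is open in $L$. So there
is an open normal subgroup $N\subseteq\ker\rho$ of $G$ with
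$\psi(L\cap N)=1$. Then $\psi$ induces a homomorphism $LN/N\to Q$. The
subgroup $LN/N$ of $G/N$ contains a marking on which this homomorphism agrees
with $\rho$. Therefore $\psi(x)=\rho(x)$.
\end{proof}

The next lemma turns this uniqueness into equations. The first half of its
proof is a compactness argument of a kind familiar from logic, where it leads
from implicit to explicit definitions.

\begin{Lem}\label{Explicit}
Let $G$ be a compact group and let $\rho:G\to Q$ be a continuous homomorphism
to a finite group. Suppose that there is a finite set $B\subseteq G$ such that
$\rho$ is the only abstract homomorphism $G\to Q$ which agrees with $\rho$ on
$B$. Then $\ker\rho$ contains an equational identity neighborhood.
\end{Lem}
\begin{proof}
Let $x\in\ker\rho$. Consider the following conditions on a map $f:G\to Q$:
\[
f|_B=\rho|_B,\qquad f(x)\neq1,\qquad
f(u)f(v)=f(w)\quad\text{whenever }uv=w.
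\]
Each of them defines a closed subset of the compact space $Q^G$, and by
assumption no $f$ satisfies them all. So finitely many of them are already
inconsistent. Thus there is a finite set $Y\subseteq G$, containing $B$ and
$x$, such that no map $f:Y\to Q$ satisfies the above conditions for all
$u,v,w\in Y$.

Call a map $h:Y\to G$ a \emph{solution} if it fixes $B$ pointwise and if
$h(u)h(v)=h(w)$ for all $u,v,w\in Y$ with $uv=w$. The set
\[
X_x=\{h(x)\mid h\text{ is a solution}\}
\]
is equational, with constants from $B$. It contains $x$, since the inclusion
is a solution. If $h$ is a solution, then $f=\rho\circ h$ satisfies the first
and the third condition, so it must violate the second. This shows that
$X_x\subseteq\ker\rho$.

There are only countably many finite systems of equations with constants from
$B$. So the compact open subgroup $\ker\rho$ is the union of countably many
compact sets $X_x$. By Baire's theorem one of them, say $X$, has an interior
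point $z$. The set $z^{-1}X$ has the required properties.
\end{proof}

The following is our main result on profinite groups.

\begin{Thm}\label{Profinite}
Let $G$ be a profinite group, let $\Gamma$ be an admissible group and let
$\phi:\Gamma\to G$ be an abstract isomorphism. Then the composite
$\Gamma\to G\to G/\Rad(G)$ is continuous. If $G$ is radical-free, then $G$ is
rigid; in particular, all abstract automorphisms of $G$ are continuous.
\end{Thm}
\begin{proof}
Let $N$ be an open normal subgroup such that $G/N$ is radical-free. By
Theorem~\ref{Isolated} and Lemma~\ref{Explicit}, $N$ contains an equational
identity neighborhood $V$. Since $VV^{-1}\subseteq N$, the subgroup
$\phi^{-1}(N)$ is open by Theorem~\ref{Criterion}. The compact group
$G/\Rad(G)$ embeds topologically in the product of these groups $G/N$, and the
first claim follows. Moreover, the intersection of all equational identity
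neighborhoods lies in $\Rad(G)$. If $\Rad(G)=1$, then $G$ is rigid by
Theorem~\ref{Criterion}.
\end{proof}

The proof also describes the topology in terms of the abstract group.

\begin{Cor}\label{Describe}
A subgroup $H$ of finite index in a radical-free profinite group is open if and
only if it is a finite union of equational sets.
\end{Cor}
\begin{proof}
If $H$ is open, then it contains an equational identity neighborhood $V$, and
finitely many sets $hV$ with $h\in H$ cover $H$. Conversely, a finite union of
equational sets is closed, and a closed subgroup of finite index is open.
\end{proof}

We turn to Galois groups. For a field $K$ with separable closure $K_s$, we put
$\Gal(K)=\Gal(K_s/K)$. Every infinite finitely generated field is Hilbertian,
see Fried--Jarden \cite[Ch.~13]{FJ}. We use the following fact.

\begin{Thm}[Weissauer]\label{Weissauer}
Let $F$ be a Galois extension of a Hilbertian field. Then every finite
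separable extension $F'\neq F$ of $F$ is Hilbertian.
\end{Thm}
\begin{proof}
See \cite[Thm.~13.9.1]{FJ}.
\end{proof}

\begin{Thm}\label{Hilbertian}
If $K$ is a Hilbertian field, then $\Gal(K)$ is rigid. In particular, for any
field $L$, every abstract isomorphism $\Gal(L)\to\Gal(K)$ is a homeomorphism.
\end{Thm}
\begin{proof}
By Theorem~\ref{Profinite}, we only need the well-known fact that $\Gal(K)$ is
radical-free. Let $R\neq1$ be a closed normal subgroup, with fixed field $F$.
Since $F\neq K_s$, there is a finite separable extension $F'\neq F$ of $F$, and
$F'$ is Hilbertian by Theorem~\ref{Weissauer}. Every symmetric group is a
Galois group over a Hilbertian field. So the open subgroup $\Gal(F')$ of $R$
maps continuously onto $\mathrm{Sym}(5)$, and $R$ is not prosolvable.
\end{proof}

\begin{Cor}\label{NU}
Suppose that $K$ and $L$ are both finitely generated extensions of $\QQ$, or
both global function fields. Let $\phi:\Gal(K)\to\Gal(L)$ be an abstract
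isomorphism. Then there is a field isomorphism $\sigma:K_s\to L_s$ with
$\sigma(K)=L$ such that
\[
\phi(g)=\sigma g\sigma^{-1}\quad\text{for all }g\in\Gal(K).
\]
In particular, every abstract automorphism of $\Gal(\QQ)$ is inner.
\end{Cor}
\begin{proof}
By Theorem~\ref{Hilbertian}, $\phi$ is a homeomorphism. For homeomorphisms, the
statement is the Neukirch--Uchida theorem in the case of number fields, see
\cite[12.2.1]{NSW}. It is due to Uchida \cite{U2} for global function fields,
and to Pop \cite{Pop} for finitely generated extensions of $\QQ$; see also
Szamuely \cite{Sz}. If $K=L=\QQ$, then $\sigma\in\Gal(\QQ)$.
\end{proof}

\begin{Cor}\label{Free}
Every free profinite group $F$ of infinite rank is rigid. In particular, its
rank is an invariant of the abstract group.
\end{Cor}
\begin{proof}
Let $\rho:F\to E$ be a continuous homomorphism onto a finite group. The regular
wreath product $W=\mathrm{Alt}(5)\wr E$ is radical-free. Almost all elements of
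a basis of $F$ lie in $\ker\rho$. We send finitely many of these to generators
of the base group of $W$, and every other basis element $x$ to
$\rho(x)\in E\subseteq W$. This defines a continuous surjection $F\to W$ which
lifts $\rho$. Hence $\Rad(F)\subseteq\ker\rho$ for every such $\rho$, so
$\Rad(F)=1$ and Theorem~\ref{Profinite} applies.
\end{proof}

The group $(\ZZ/2)^\NN$ shows that Theorem~\ref{Profinite} needs some
hypothesis on the radical. It is not enough to exclude abelian normal
subgroups. In fact, the pro-$p$ analog of Corollary~\ref{Free} is false.

\begin{Ex}\label{ProP}
Let $F$ be the free pro-$p$ group on a basis $x_0,x_1,x_2,\ldots$ converging
to~$1$. For $n\geq1$, let $\alpha_n$ be the continuous automorphism which maps
$x_n$ to $x_nx_0$ and fixes the other basis elements. Choose a nonprincipal
ultrafilter $\mathcal U$ on the positive integers and put
$\alpha(w)=\lim_{\mathcal U}\alpha_n(w)$. Then $\alpha$ is an abstract
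endomorphism of $F$. We claim that it is a discontinuous automorphism.

The Magnus map $x_i\mapsto1+X_i$ embeds $F$ in the algebra of all formal power
series over $\FF_p$ in noncommuting variables $X_0,X_1,\ldots$, with the
topology of coefficientwise convergence. Let $F_j$ be the closed normal
subgroup of all $w$ such that $w-1$ has no terms of degree less than $j$. It is
invariant under each $\alpha_n$, and hence under $\alpha$. The group
$F_j/F_{j+1}$ embeds in the space of homogeneous series $f$ of degree $j$, where
$\alpha_n$ acts by the substitution $X_n\mapsto X_n+X_0$.

Let $\mu$ be a monomial which does not involve $X_n$. The coefficient of $\mu$
in $\alpha_n(f)-f$ is a sum of coefficients of $f$ at monomials with fewer
occurrences of $X_0$ than $\mu$. We pass to the limit along $\mathcal U$ and
find the following. If all monomials in $f$ contain $X_0$ at least $r$ times,
then all monomials in $\alpha(f)-f$ contain it at least $r+1$ times. Thus
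$(\alpha-1)^{j+1}=0$ on $F_j/F_{j+1}$. So $\alpha$ is bijective on each
$F_j/F_{j+1}$, hence on each $F/F_j$, and hence on $F=\varprojlim F/F_j$.

Finally, $\alpha$ fixes every $x_i$. But for $w=x_1x_2x_3\cdots$, the
coefficient of $X_0$ is $0$ in $w$ and $1$ in $\alpha(w)$. Therefore $\alpha$
is not continuous.
\end{Ex}

We finish by removing the assumption that $G$ is totally disconnected. By a
\emph{compact simple Lie group} we mean a compact connected centerless Lie
group with simple Lie algebra. Such a group is divisible and abstractly simple.
Here we can use van der Waerden's commutators directly.

\begin{Lem}\label{vdW}
Let $U$ be an identity neighborhood in a compact simple Lie group $S$. Then
$U$ contains an identity neighborhood of the form $[a_1,S]\cdots[a_m,S]$, with
$a_1,\ldots,a_m\in S$.
\end{Lem}
\begin{proof}
This is \cite[Lemma~6]{Kr} with $D=G=S$; see also \cite{vdW}.
\end{proof}

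\begin{Thm}\label{Compact}
Every radical-free compact group $G$ is rigid.
\end{Thm}
\begin{proof}
Let $I$ be the intersection of all equational identity neighborhoods in $G$. By
Theorem~\ref{Criterion}, we have to show that $I=\{1\}$.

The center of the identity component $G^\circ$ is a closed abelian normal
subgroup of $G$, so it is trivial. Hence $G^\circ$ is a direct product
$\prod_i S_i$ of compact simple Lie groups, see Hofmann--Morris
\cite[9.19 and 9.24]{HM}. The $S_i$ are the minimal normal subgroups of
$G^\circ$, so they are permuted by $G$. The orbits are finite. Indeed, by the
Peter--Weyl theorem a given $S_i$ has nontrivial image in some Lie quotient of
$G$. The product of any finitely many conjugates of $S_i$ embeds in this
quotient, which bounds their number.

Let $P$ be the product of the factors in one orbit. We first show that $P$ is
equational in $G$. Choose $c\in P$ with nontrivial component in each factor of
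$P$, and let $D$ be the product of the $G$-conjugacy classes of $c$ and
$c^{-1}$. The set $D\subseteq P$ is equational, compact, symmetric and
invariant under conjugation. It contains $1$, and it contains a nontrivial
commutator $[c,u]\in S_i$ for each factor $S_i$ of $P$. So $D$ generates $P$ as
an abstract group. By Baire's theorem some power of $D$ has interior points in
$P$. By compactness, $P=D^m$ for large $m$.

If $S_i$ is a factor of $P$ and $a\in S_i$, then $[a,S_i]=[a,P]$ is equational
in $G$. By Lemma~\ref{vdW}, the identity of $P$ has a basis of neighborhoods
$V$ which are equational in $G$. For such a $V$ and for $a\in P$, the set
$\{x\in G\mid[a,x]\in V\}$ is an equational identity neighborhood in $G$.
Letting $V$, $a$ and $P$ vary, we conclude that
$I\subseteq\Cen_G(G^\circ)$.

The group $G^\circ$ is divisible, so every abstract homomorphism from $G$ to a
finite group factors through the profinite group $G/G^\circ$. The conclusion
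of Theorem~\ref{Isolated} therefore holds for $G$. By Lemma~\ref{Explicit},
$I$ lies in the preimage $R$ of $\Rad(G/G^\circ)$. Now
$R\cap\Cen_G(G^\circ)$ is a closed normal subgroup of $G$ which meets
$G^\circ$ trivially. It embeds in $\Rad(G/G^\circ)$, so it is prosolvable and
hence trivial. Thus $I=\{1\}$.
\end{proof}

\end{document}
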